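\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\e}{\varepsilon}

\begin{document}
\title[Squarefree Integers in Progressions to Almost All Moduli]{Squarefree Integers in Arithmetic Progressions to Almost All Moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{11N25, 11N69 and 11D45}

\begin{abstract}
Let $\vartheta=(9+\sqrt3)/12=0.8943\ldots$. We prove that, for all but a power-saving proportion of the moduli $q\le X^{\vartheta-\e}$, the squarefree integers up to $X$ are equidistributed in every reduced residue class modulo $q$. This was known with exponent $3/4$ by work of Liu, Shparlinski and Zhang, and for a positive proportion of moduli with exponent $196/261=0.7509\ldots$ by work of Mangerel. We also show that for almost all $q$ every reduced class contains a squarefree integer below $q^{1.089}$.

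The proof uses no exponential sums. We reduce the problem to counting short arithmetic progressions all of whose terms have a large square factor. We then go beyond the lattice point bound for this count by a determinant method, in which the auxiliary curves are controlled by averaging over the auxiliary modulus.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
How short can an arithmetic progression be and still contain its fair share of squarefree integers? Let $\mu$ be the M\"obius function, so that $\mu^2$ detects these integers, and for $(a,q)=1$ put
$$
\Delta(X;q,a):=\sum_{\substack{n\le X\\ n\equiv a \bmod q}}\mu^2(n)-\frac1{\phi(q)}\sum_{\substack{n\le X\\ (n,q)=1}}\mu^2(n).
$$
One expects that
\begin{equation}\label{eq:equi}
\max_{(a,q)=1}|\Delta(X;q,a)|=o(X/q)
\end{equation}
whenever $q\le X^{1-\e}$. Prachar \cite{Pra} proved \eqref{eq:equi} for $q\le X^{2/3-\e}$, and Nunes \cite{Nun} reached $X^{25/36-\e}$ for squarefree $q$.

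More is known if some moduli may be discarded. Hooley \cite{Hoo} obtained \eqref{eq:equi} for a positive proportion of $q\le X^{3/4-\e}$, and Liu, Shparlinski and Zhang \cite{LSZ} for almost all such $q$. Mangerel \cite{Man} passed the exponent $3/4$ by the $q$-van der Corput method. He treated every sufficiently smooth squarefree $q\le X^{196/261-\e}$, hence a positive proportion of all moduli, and also almost all smooth moduli in a range slightly beyond $X^{3/4}$. Here $196/261=3/4+1/1044$.

In this paper we close more than half of the gap between $3/4$ and $1$, for almost all moduli and with no hypothesis on their factorization. Set
$$
\vartheta:=\frac{9+\sqrt3}{12}=0.89433\ldots.
$$

\begin{thm}\label{thm:BV}
For every $\e>0$ there is an $\eta>0$ such that
$$
\sum_{q\le X^{\vartheta-\e}}\ \max_{(a,q)=1}|\Delta(X;q,a)|\ll_\e X^{1-\eta}.
$$
\end{thm}

Because of the power saving, the result passes to natural families of moduli.

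\begin{cor}\label{cor:almost}
For every $\e>0$ there is an $\eta>0$ such that, if $2\le Q\le X^{\vartheta-\e}$, then all but $O_\e(QX^{-\eta})$ moduli $q\le Q$ satisfy
$$
\max_{(a,q)=1}|\Delta(X;q,a)|\le X^{1-\eta}/q.
$$
In particular, this holds for almost all primes $q\le Q$ and, for each fixed $\kappa>0$, for almost all $X^\kappa$-smooth $q\le Q$.
\end{cor}

We deduce Theorem \ref{thm:BV} from a bound for the number of exceptional progressions that is valid in the whole conjectured range. We write $q\sim Q$ for $Q<q\le 2Q$.

\begin{thm}\label{thm:pairs}
For every $\e\in(0,1)$ there is an $\eta>0$ with the following property. If $X$ is large enough in terms of $\e$ and $1/2\le Q\le X^{1-\e}$, then there are at most $Q^2X^{-\vartheta+\e}$ pairs $(q,a)$ with $q\sim Q$, $a\in(\Z/q\Z)^\times$ and $|\Delta(X;q,a)|>X^{1-\eta}/Q$.
\end{thm}

Our last result concerns the least squarefree positive integer $n(q,a)$ in a reduced class $a \bmod q$, which was studied by Prachar \cite{Pra} and Erd\H os \cite{Erd}. It should be $O_\e(q^{1+\e})$. Heath-Brown \cite{HB82} obtained the exponent $13/9$, Nunes \cite{Nun} obtained $36/25$ for squarefree $q$, and \cite{LSZ} gives $4/3$ for almost all $q$. Theorem \ref{thm:BV} lowers the last of these to $1/\vartheta=1.118\ldots$, but one can do better.

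\begin{thm}\label{thm:least}
Let $\lambda:=(3\sqrt{15}-4)/7=1.08842\ldots$. For every $\e>0$ there is an $\eta>0$ such that all but $O_\e(Q^{1-\eta})$ moduli $q\le Q$ satisfy
$$
\max_{(a,q)=1}n(q,a)\le q^{\lambda+\e}.
$$
\end{thm}

\begin{rem}
We do not reach the conjectured exponent $1$; Remark \ref{rem:limit} states an estimate that would give it. Also, our theorems allow exceptional moduli. They improve the density statements of \cite{Man}, but they do not contain its theorem on individual smooth moduli.
\end{rem}

\subsection{Proof Strategy}
Put $H=X/Q$, and ignore factors $X^{o(1)}$. If equidistribution fails in a class $a\bmod q$ with $q\sim Q$, then for some large $D$ about $H$ members of the class are divisible by $p^2$ for a prime $p\sim D$. An averaging argument in the manner of Varnavides \cite{Var} then finds about $H^2$ short subprogressions having $K$ such terms, for any fixed $K$. If about $Q$ moduli are bad, we get $QH^2=XH$ essentially distinct progressions. Thus a bound $X^{1+\theta}$ for the number of such progressions gives the level $1-\theta$. This is a question of arithmetic Kakeya type (see \cite{GR}) for one particular set.

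Fixing the primes attached to $k$ of the terms confines the first term and the common difference to a lattice of determinant about $D^{2k}$. As in Greaves' work on binary forms \cite{Gre}, this gives the bound $D^k+X^2/D^k$. It is as good as we could wish when $D^k=X$. However, $k$ must be an integer, and the bound is only $X^{6/5}$ for $D=X^{2/5}$ and $X^{8/7}$ for $D=X^{2/7}$.

Our main step is to use one more prime without fixing it. On the lattice, the next term of the progression is a linear form $L(y)$, with very large coefficients, on a small box. We must bound the number of $p\sim D$ for which $p^2$ divides one of its values. We fix $p$ only modulo an auxiliary integer $e$, and apply the determinant method of Bombieri and Pila \cite{BP} and Heath-Brown \cite{HB02} to the integers
$$
p^bL(y)^cM(y)^{C-c}\qquad(0\le c\le C,\ -2c\le b\le B),
$$
where $M$ is a form complementary to $L$. Grouping the entries by $c$ shows that the determinant is divisible by a high power of $e$. Grouping them by $b$ shows that it is small. The negative powers of $p$ play the same role as in Coppersmith-type factoring algorithms \cite{BDH}.

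This places the solutions in each class modulo $e$ on a curve of bounded degree. Summing the known bounds for points on curves over all classes would lose a power of $X$. Instead we compare the curves for moduli $e$ that differ in one prime factor, an idea from Salberger's global determinant method \cite{Sal}; see \cite{OAI} for another recent use of many small auxiliary primes. We then average over $e$, as in Gallagher's larger sieve \cite{Gal}. The outcome is that the number of solutions is bounded by the number of classes \emph{plus} the number of points on a single curve, rather than by their product.

\subsection{Conventions}
In the proofs, $X$ tends to infinity along a sequence. Quantities called \emph{fixed} are independent of $X$, all others may depend on $X$, and implied constants depend only on fixed quantities. An $o(1)$ attached to a family of objects is the same for all its members. Upper bounds proved in this way are automatically uniform, since for each $X$ they may be applied to the worst admissible object. A vector in $\Z^2$ is \emph{primitive} if its coordinates are coprime.

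\section{Reduction to the Key Estimate}\label{sec:reduction}

\subsection{Removing the small primes}
\begin{lem}\label{lem:sieve}
Let $q\le X$, $(a,q)=1$ and $2\le z\le X^{1/4}$. Let $E$ be the number of positive integers $n\le X$ with $n\equiv a\pmod q$ that are divisible by $p^2$ for some prime $p>z$. Then
$$
|\Delta(X;q,a)|\le X^{o(1)}\left(\frac X{qz}+z^2+E\right).
$$
\end{lem}
\begin{proof}
Put $c_q:=\sum_{(d,q)=1}\mu(d)d^{-2}$. The identity $\mu^2(n)=\sum_{d^2\mid n}\mu(d)$ gives
$$
\frac1{\phi(q)}\sum_{\substack{n\le X\\(n,q)=1}}\mu^2(n)
=\frac1{\phi(q)}\sum_{\substack{d\le\sqrt X\\(d,q)=1}}\mu(d)\left(\frac{\phi(q)X}{qd^2}+O(X^{o(1)})\right)
=\frac{c_qX}q+O\left(\frac{X^{1/2+o(1)}}q\right).
$$
Apply the same identity in the progression. The terms $d\le z^2$ contribute $c_qX/q+O(X/(qz^2)+z^2)$. By the divisor bound, the others contribute at most $X^{o(1)}$ times the number of $n$ in the progression with $d^2\mid n$ for some $d>z^2$. If $d$ has a prime factor exceeding $z$, then $n$ is counted by $E$. Otherwise $d$ has a divisor $d'\in(z,z^2]$, necessarily coprime to $q$. The number of such $n$ is at most
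$$
\sum_{z<d'\le z^2}\left(\frac X{qd'^2}+1\right)\ll\frac X{qz}+z^2.\qedhere
$$
\end{proof}

\subsection{Passing to short progressions}
Let $\mc B(X,D)$ be the set of positive integers $n\le X$ divisible by $p^2$ for some prime $p\sim D$. Given $K\ge2$ distinct integers $j_1,\dots,j_K$, consider the primitive vectors $(n,r)\in\Z^2$ for which there are distinct primes $p_1,\dots,p_K\sim D$ with
\begin{equation}\label{eq:NK}
0<|n+j_ir|\le X,\qquad p_i^2\mid n+j_ir\qquad(1\le i\le K).
\end{equation}
Define $N_K(X,D)$ to be the maximum, over $j_1,\dots,j_K$, of the number of these vectors.

\begin{lem}\label{lem:amplify}
Fix $K\ge2$ and $c>0$, and let $D\ge X^c$ and $1/2\le Q\le X^{1-c}$. Let $\mc E$ be a set of pairs $(q,a)$ with $q\sim Q$ and $a\in(\Z/q\Z)^\times$. Suppose that each of the classes $a\bmod q$ contains at least $X^{1-o(1)}/Q$ elements of $\mc B(X,D)$. Then
$$
|\mc E|\,(X/Q)^2\le X^{o(1)}N_K(X,D).
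$$
\end{lem}
\begin{proof}
Put $H:=\lceil X/Q\rceil$. Take $(q,a)\in\mc E$, with $1\le a\le q$. The set
$$
\mc H:=\{h\in\Z:a+qh\in\mc B(X,D)\}\subseteq[0,H)
$$
has at least $\rho H$ elements, where $\rho=X^{-o(1)}\le1$ is independent of $(q,a)$. Set
$$
J:=\lceil4K/\rho\rceil,\qquad G:=\lceil12/\rho\rceil,\qquad R:=\lfloor H/J\rfloor.
$$
Then $J,G=X^{o(1)}$ and $R=HX^{-o(1)}$. For each of the $2HR$ pairs $(h,r)$ with $-H\le h<H$ and $1\le r\le R$, let $\nu(h,r)$ count the $j\in\{1,\dots,J\}$ with $h+jr\in\mc H$. We have
$$
\sum_{h,r}\nu(h,r)=JR|\mc H|\ge\rho JHR.
$$
The pairs with $\nu<K$ contribute at most $2KHR\le\rho JHR/2$. Since $\nu\le J$, at least $\rho HR/2$ pairs have $\nu\ge K$.

Let $g:=(a+qh,qr)$. Then $g$ is coprime to $q$ and divides $r$. A given value of $g$ therefore arises from at most $(2H/g+1)R/g\le3HR/g^2$ pairs, and the values $g>G$ arise from at most $3HR/G\le\rho HR/4$ pairs in all. Hence there are at least $\rho HR|\mc E|/4$ quadruples $(q,a,h,r)$ with $\nu\ge K$ and $g\le G$.

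For such a quadruple, $(n',r'):=g^{-1}(a+qh,qr)$ is primitive. There are $j_1<\dots<j_K$ in $\{1,\dots,J\}$ and primes $p_i\sim D$ such that $g(n'+j_ir')$ lies in $[1,X]$ and is divisible by $p_i^2$. As $D>G$, we have $p_i^2\mid n'+j_ir'$. As $D>J$, a repeated prime would divide both $r'$ and $n'$, so the $p_i$ are distinct. Thus the vector $(a+qh,qr)$ takes at most $GJ^KN_K(X,D)$ values. This vector and the divisor $q$ of its second coordinate determine the quadruple, so the divisor bound completes the proof.
\end{proof}

\subsection{The key estimate}
Part (i) below is the standard lattice point bound. Part (ii) improves on it when $X$ lies well between two consecutive powers of $D$.

\begin{prop}\label{prop:key}
Fix an integer $k\ge2$.

\noindent\textup{(i)} For all $X,D\ge1$ we have $N_k(X,D)\ll D^k+X^2D^{-k}$.

\noindent\textup{(ii)} Fix $\delta,\theta>0$ such that $k\delta<1$, $(k+1)\delta>1+\theta$ and
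\begin{equation}\label{eq:cond}
3\theta^2>2\big((k+1)\delta-1-\theta\big)(1-2\delta-2\theta).
\end{equation}
If $D=X^{\delta+o(1)}$, then $N_{k+1}(X,D)\le X^{1+\theta+o(1)}$.
\end{prop}

The proof occupies the next three sections.

\section{Square Divisors of a Linear Form: The Determinant Method}\label{sec:det}

The main input to Proposition \ref{prop:key} is the following theorem.

\begin{thm}\label{thm:linear}
Fix real numbers $0\le\tau<\sigma<\delta$ such that
\begin{equation}\label{eq:lincond}
3(\sigma-\tau)^2>2(\delta-\sigma)\big(1-2\delta-2(\sigma-\tau)\big).
\end{equation}
Let $D=X^{\delta+o(1)}$, and let $Y_1,Y_2\ge1$ satisfy $Y_1Y_2\le X^{2\tau+o(1)}$. Let $L(y)=\alpha_1y_1+\alpha_2y_2$ be a non-zero integral linear form with $|\alpha_1|Y_1+|\alpha_2|Y_2\le X^{1+o(1)}$. Then there are at most $X^{\sigma+o(1)}$ primes $p\sim D$ for which some primitive $y\in\Z^2$ satisfies
\begin{equation}\label{eq:points}
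|y_1|\le Y_1,\qquad|y_2|\le Y_2,\qquad L(y)\ne0,\qquad p^2\mid L(y).
\end{equation}
\end{thm}

We keep these hypotheses throughout this section and the next.

\subsection{Preparation}
Only $O(1)$ primes $p\sim D$ divide $(\alpha_1,\alpha_2)$. Discarding them and dividing $L$ by $(\alpha_1,\alpha_2)$, we may assume that $\alpha_1$ and $\alpha_2$ are coprime. We can then choose a form $M$ such that $L,M$ is a $\Z$-basis of the integral linear forms in $y$.

For each prime $p$ to be counted, choose one primitive $y$ satisfying \eqref{eq:points}, and let $\mc T$ be the set of the resulting points $x=(p,y)$. Distinct points of $\mc T$ have distinct first coordinates. We must show that $|\mc T|\le X^{\sigma+o(1)}$.

By a \emph{curve} we mean a non-zero polynomial $F\in\Q[t,y_1,y_2]$ that is homogeneous in $y=(y_1,y_2)$, taken up to scalar multiples. Its degree is its total degree, and irreducibility is meant over $\Q$. Factors of curves are again curves. B\'ezout's theorem, applied in the charts $y_1=1$ and $y_2=1$, shows that two coprime curves of bounded degree have $O(1)$ common zeros in $\mc T$.

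\subsection{Constructing the auxiliary curves}
\begin{lem}\label{lem:aux}
There is a fixed $A$ such that the following holds for large $X$. For all integers $e\ge X^\sigma$ and $p_0$, the points $(p,y)\in\mc T$ with $p\equiv p_0\pmod e$ lie on a curve of degree at most $A$.
\end{lem}
\begin{proof}
Let $B,C$ be fixed positive integers, to be chosen, and consider the functions
$$
f_{b,c}(t,y):=t^bL(y)^cM(y)^{C-c}\qquad(0\le c\le C,\ -2c\le b\le B).
$$
They are linearly independent. They take integer values on $\mc T$, because
\begin{equation}\label{eq:rows}
f_{b,c}=(L/t^2)^cM^{C-c}\,t^{b+2c}.
\end{equation}
Form the matrix whose columns correspond to these functions and whose rows list their values at the points of our residue class. It suffices to show that the columns are linearly dependent. Indeed, a non-trivial linear combination of the $f_{b,c}$ then vanishes at all these points, and multiplying it by $t^{2C}$ gives a curve of degree at most $A:=B+3C$. We may assume that there are at least as many rows as columns. Let $\mc D\in\Z$ be any maximal minor.

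First group the columns by $c$. By \eqref{eq:rows}, each group consists of the functions $(L/t^2)^cM^{C-c}t^i$ with $0\le i\le B+2c$. Unimodular column operations replace $t^i$ by $(t-p_0)^i$. Hence
\begin{equation}\label{eq:div}
e^S\mid\mc D,\qquad S:=\sum_{c=0}^C\binom{B+2c+1}2.
\end{equation}

Now return to the original columns and group them by $b$. Put $\gamma=\gamma(b):=\max\{0,\lceil-b/2\rceil\}$. The group with index $b$ consists of the functions
$$
t^bL^\gamma\cdot L^{c-\gamma}M^{C-c}\qquad(\gamma\le c\le C).
$$
The forms $L^{c-\gamma}M^{C-c}$ are a $\Z$-basis of the integral binary forms of degree $C-\gamma$. Unimodular column operations therefore replace them by the monomials $y_1^iy_2^{C-\gamma-i}$. The product of the maxima of these monomials on the box is at most $(Y_1Y_2)^{(C-\gamma)(C-\gamma+1)/2}$. On $\mc T$ we have $t=X^{\delta+o(1)}$ and $|L|\le X^{1+o(1)}$, so
\begin{equation}\label{eq:size}
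|\mc D|\le X^{U+o(1)},\qquad U:=\sum_{b=-2C}^B(C-\gamma+1)\big(b\delta+\gamma+(C-\gamma)\tau\big).
\end{equation}

Take $B=\lfloor\beta C\rfloor$, where $\beta:=(\sigma-\tau)/(\delta-\sigma)$. As $C\to\infty$,
$$
\frac S{C^3}\to\frac12\int_0^1(\beta+2u)^2\,du=\frac{\beta^2}2+\beta+\frac23.
$$
Separating $b\ge0$ from $b<0$, we also have
\begin{align*}
\frac U{C^3}&\to\int_0^\beta(\delta u+\tau)\,du+2\int_0^1(1-u)\big((1-2\delta)u+\tau(1-u)\big)\,du\\
&=\frac{\delta\beta^2}2+\tau\beta+\frac{1-2\delta+2\tau}3.
\end{align*}
Consequently
$$
\frac{\sigma S-U}{C^3}\to\frac{(\sigma-\tau)^2}{2(\delta-\sigma)}-\frac{1-2\delta-2(\sigma-\tau)}3,
$$
which is positive by \eqref{eq:lincond}. Fix $C$ so large that $B\geq 1$ and $\sigma S>U$. For large $X$, \eqref{eq:div} and \eqref{eq:size} then force $\mc D=0$.
\end{proof}

\section{Points on the Auxiliary Curves: Averaging over the Modulus}\label{sec:curves}

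Let $A$ be as in Lemma \ref{lem:aux}. Let $\mf m$ be the largest number of points of $\mc T$ on an irreducible curve of degree at most $A$.

\subsection{Reduction to one curve}
\begin{lem}\label{lem:one}
For every fixed integer $J\ge1$,
$$
|\mc T|\ll X^{\sigma+\sigma/J}+X^{o(1)}\mf m.
$$
\end{lem}
\begin{proof}
Put $P:=X^{\sigma/J}$, and let $\mc M$ be the set of products of $J$ distinct primes in $(P,2P]$. Then $|\mc M|=X^{\sigma-o(1)}$, and $X^\sigma<e\ll X^\sigma$ for every $e\in\mc M$.

For each $e\in\mc M$ and each class modulo $e$, choose a curve as in Lemma \ref{lem:aux}. For $x=(p,y)\in\mc T$, choose an irreducible factor $F_e(x)$, vanishing at $x$, of the curve attached to $p\bmod e$. Once $p\bmod e$ is known, there are at most $A$ possibilities for $F_e(x)$.

Suppose that $e,e'\in\mc M$ have $J-1$ prime factors in common. In each class modulo $[e,e']$, the pair $(F_e(x),F_{e'}(x))$ takes at most $A^2$ values. Two distinct irreducible curves share $O(1)$ points of $\mc T$, and $[e,e']\ll X^\sigma P$. Therefore
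\begin{equation}\label{eq:neighbours}
|\{x\in\mc T:F_e(x)\ne F_{e'}(x)\}|\ll X^\sigma P.
\end{equation}
Any element of $\mc M$ can be turned into any other by at most $J$ changes of one prime. So \eqref{eq:neighbours} holds for all $e,e'\in\mc M$.

Choose $e_0\in\mc M$, and put $F(x):=F_{e_0}(x)$ and $\mc T_e:=\{x\in\mc T:F_e(x)=F(x)\}$. By \eqref{eq:neighbours}, either $|\mc T|\ll X^\sigma P$ and we are done, or $|\mc T_e|\ge|\mc T|/2$ for every $e\in\mc M$. Assume the latter. On $\mc T_e$ the map $x\mapsto(p\bmod e,F(x))$ takes at most $Ae$ values. By the Cauchy--Schwarz inequality,
$$
|\mc T|^2\ll X^\sigma\,\big|\{(x,x')\in\mc T^2:F(x)=F(x'),\ e\mid p-p'\}\big|.
$$
We sum this over $e\in\mc M$, noting that $F$ does not depend on $e$. The pairs with $x=x'$ are counted $|\mc M|$ times each. There are at most $|\mc T|\mf m$ pairs with $x\ne x'$ and $F(x)=F(x')$. For these $0<|p-p'|\le D$, so each is counted at most $X^{o(1)}$ times. Hence
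$$
|\mc M||\mc T|^2\ll X^\sigma\big(|\mc M||\mc T|+X^{o(1)}|\mc T|\mf m\big),
$$
and the lemma follows.
\end{proof}

\subsection{Points on one curve}
Curves of degree at least $2$ in $t$ are handled by the usual $p$-adic argument (compare \cite[Lemma 2]{HB12}), which we give in full because our box may be lopsided. For the remaining curves we use the condition $p^2\mid L(y)$ again.

\begin{lem}\label{lem:curve}
We have $\mf m\le X^{\tau+o(1)}$.
\end{lem}
\begin{proof}
Let $F$ be an irreducible curve of degree at most $A$, and let $\mc T_F$ be the set of its zeros in $\mc T$. Write $a$ and $c$ for its degrees in $t$ and $y$.

Consider the polynomials of degree at most $a$ in $t$, homogeneous of degree $c$ in $y$, that vanish on $\mc T_F$. They form the solution space of a linear system in $O(1)$ unknowns, with integer coefficients of size $X^{O(1)}$. This space contains $F$, so by Cramer's rule it contains a non-zero integral polynomial with coefficients of size $X^{O(1)}$. If that polynomial is not a scalar multiple of $F$, then it is coprime to $F$, and $|\mc T_F|\ll1$. We may thus assume that $F$ has integer coefficients of size $X^{O(1)}$.

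\smallskip
\noindent\emph{Case 1: $a\le1$.} Since $L$ has no zeros in $\mc T$ and $F$ is irreducible, we may assume that $L\nmid F$. Expressing $F$ in terms of $t,L,M$, we get
$$
F\equiv(c_0+c_1t)M^c\pmod L
$$
in $\Z[t,y_1,y_2]$, with integers $c_0,c_1$ of size $X^{O(1)}$ that are not both zero. If $(p,y)\in\mc T_F$, then $p^2\mid L(y)$, and $p\nmid M(y)$ because $y$ is primitive. Hence $p^2\mid c_0+c_1p$. So $p$ divides $c_0$, and it divides $c_1$ if $c_0=0$. Either way $p$ divides a given non-zero integer of size $X^{O(1)}$, and $|\mc T_F|\ll1$.

\smallskip
\noindent\emph{Case 2: $a\ge2$.} The curve $\partial_tF$ is coprime to $F$, so we may discard the $O(1)$ points of $\mc T_F$ at which it vanishes. Fix $\kappa>\tau$. At each remaining point, $\partial_tF$ is a non-zero integer with $O(1)$ prime factors exceeding $X^\kappa$. There is thus a set of $O(1)$ primes $\ell\sim X^\kappa$ such that every remaining point has $\ell\nmid\partial_tF(p,y)$ for one of them. As $y$ is primitive, $\ell$ does not divide both $y_1$ and $y_2$. By symmetry it suffices to count, for one $\ell$, the points with $\ell\nmid y_2\,\partial_tF(p,y)$.

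Put $z:=y_1/y_2\in\Z_\ell$. Then $p$ is a simple root of $F(t,z,1)$ modulo $\ell$, so $(p,z)$ lies in one of at most $a\ell$ classes modulo $\ell$. Consider one class, and let $(p_0,z_0)$ come from one of its points. By Hensel's lemma there is a power series $\varphi\in\Z_\ell[[Z]]$ such that $p=\varphi(z-z_0)$ at every point of the class.

Let $N$ be a fixed positive integer. Evaluate the $2N$ monomials
$$
t^iy_1^jy_2^{N-1-j}\qquad(i\in\{0,1\},\ 0\le j<N)
$$
at any $2N$ points of the class, and let $\mc D$ be the resulting determinant. After division by the unit $y_2^{N-1}$, the row belonging to a point has the form $\sum_{u\ge0}(z-z_0)^u\mathbf c_u$, where the vectors $\mathbf c_u\in\Z_\ell^{2N}$ do not depend on the point. Expand $\mc D$ by multilinearity. Terms with a repeated index $u$ vanish, and $\ell\mid z-z_0$, so $\ell^{N(2N-1)}\mid\mc D$. On the other hand,
$$
|\mc D|\ll D^N(Y_1Y_2)^{N(N-1)}\le X^{N\delta+2N(N-1)\tau+o(1)}.
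$$
Choose $N$ so that $(2N-1)\kappa>\delta+2(N-1)\tau$. Then $\mc D=0$ for large $X$. The points of the class therefore lie on a curve of bounded degree whose degree in $t$ is at most $1$. This curve is coprime to $F$, so the class has $O(1)$ points. We conclude that $|\mc T_F|\ll X^\kappa$ for every fixed $\kappa>\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Since $\tau<\sigma$, Lemmas \ref{lem:one} and \ref{lem:curve} give $|\mc T|\ll X^{\sigma+\sigma/J}$ for every fixed $J$.
\end{proof}

\section{Applying the Linear Form Bound: Proof of Proposition \ref{prop:key}}

Take $K=k$ in part (i) and $K=k+1$ in part (ii). Given distinct integers $j_1,\dots,j_K$, put $L_i(n,r):=n+j_ir$ and $\|v\|:=\max_{i\le K}|L_i(v)|$. This is a norm on $\R^2$, and its unit ball has area at most $4$ because $|j_1-j_2|\ge1$. For $m\le K$ and distinct primes $p_1,\dots,p_m\sim D$, the lattice
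$$
\Lambda:=\{v\in\Z^2:p_i^2\mid L_i(v)\text{ for }1\le i\le m\}
$$
has determinant $(p_1\cdots p_m)^2\geq D^{2m}$.

\begin{lem}\label{lem:lattice}
The lattice $\Lambda$ has a basis $b_1,b_2$ with the following properties, where $Y_i:=3X/\|b_i\|$. We have $Y_1\ge Y_2$ and $Y_1Y_2\le18X^2D^{-2m}$, and if $\|y_1b_1+y_2b_2\|\le X$ then $|y_i|\le Y_i$ for $i=1,2$. In particular, $\Lambda$ contains $O(1+X^2D^{-2m})$ primitive vectors of $\Z^2$ of norm at most $X$.
\end{lem}
\begin{proof}
Let $b_1$ be a shortest non-zero vector of $\Lambda$, and let $b_2$ be a shortest vector completing it to a basis. Then $Y_1\ge Y_2$. The unit ball contains the parallelogram with vertices $\pm b_i/\|b_i\|$, so $2\det\Lambda\le4\|b_1\|\|b_2\|$. This gives the bound for $Y_1Y_2$.

For real $s$, rounding $s$ to the nearest integer shows that $\|b_2+sb_1\|\ge\|b_2\|-\|b_1\|/2\ge\|b_2\|/2$. So $v=y_1b_1+y_2b_2$ satisfies $|y_2|\|b_2\|\le2\|v\|$, and then $|y_1|\|b_1\|\le3\|v\|$.

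Finally, if $Y_2<1$, the only possible primitive vectors of norm at most $X$ are $\pm b_1$. If $Y_2\ge1$, there are at most $9Y_1Y_2$ vectors of norm at most $X$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
(i) Apply Lemma \ref{lem:lattice} with $m=k$, and sum over the $O(D^k)$ choices of primes.

(ii) It suffices to show that each choice of $p_1,\dots,p_k$ gives at most $X^{1+\theta-k\delta+o(1)}$ primitive solutions $v=(n,r)$ of \eqref{eq:NK}. Apply Lemma \ref{lem:lattice} with $m=k$. If $Y_2<1$, there are at most two solutions. Otherwise, put
$$
L(y):=L_{k+1}(y_1b_1+y_2b_2),\qquad\tau:=1-k\delta,\qquad\sigma:=\tau+\theta.
$$
The coefficients of $L$ satisfy $|\alpha_i|Y_i\le\|b_i\|Y_i=3X$, and $Y_1Y_2\le X^{2\tau+o(1)}$. Our hypotheses say that $0<\tau<\sigma<\delta$, and \eqref{eq:cond} is exactly \eqref{eq:lincond}. Moreover, $y$ is primitive whenever $v$ is. By Theorem \ref{thm:linear}, at most $X^{\sigma+o(1)}$ primes $p_{k+1}$ can occur. Since $(k+1)\delta>1$, Lemma \ref{lem:lattice} with $m=k+1$ shows that each of them gives $O(1)$ solutions. As $\sigma=1+\theta-k\delta$, this is the required bound.
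\end{proof}

\section{Proof of Theorems \ref{thm:BV}, \ref{thm:pairs} and \ref{thm:least}}

\subsection{Equidistribution}
Put
$$
\theta_0:=1-\vartheta=\frac1{6+2\sqrt3}.
$$

\begin{lem}\label{lem:uniform}
Fix $\delta\in(0,1/2]$ and $\theta\in(\theta_0,1/6)$. There is a fixed $K\ge2$ such that $N_K(X,D)\le X^{1+\theta+o(1)}$ whenever $D=X^{\delta+o(1)}$.
\end{lem}
\begin{proof}
Let $k:=\lfloor(1+\theta)/\delta\rfloor\ge2$. If $k\delta\ge1-\theta$, take $K=k$ and use Proposition \ref{prop:key}(i). Otherwise
$$
0<(k+1)\delta-1-\theta<\delta-2\theta,
$$
and we take $K=k+1$. By Proposition \ref{prop:key}(ii), we need only check \eqref{eq:cond}. It is clear if $1-2\delta-2\theta\le0$. If not, its right-hand side is at most
$$
(2\delta-4\theta)(1-2\delta-2\theta)\le\frac{(1-6\theta)^2}4<3\theta^2,
$$
by the inequality of arithmetic and geometric means and the bound $\theta>\theta_0$.
\end{proof}

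\begin{proof}[Proof of Theorem \ref{thm:pairs}]
Suppose that the theorem fails for some $\e$, whatever the choice of $\eta$. Then along a sequence $X\to\infty$ there are $Q\le X^{1-\e}$ and more than $Q^2X^{-\vartheta+\e}$ pairs $(q,a)$ with $q\sim Q$ and $|\Delta(X;q,a)|\ge X^{1-o(1)}/Q$.

Apply Lemma \ref{lem:sieve} with $z=X^{\e/4}$. Its first two terms are at most $X^{1-\e/4}/Q$, so each of these pairs has $E\ge X^{1-o(1)}/Q$. Split the primes in $(z,X^{1/2}]$ into $O(\log X)$ dyadic ranges and use the pigeonhole principle twice. We obtain $D\in[z,X^{1/2}]$ and a set $\mc E$ satisfying the hypotheses of Lemma \ref{lem:amplify}, with $|\mc E|\ge Q^2X^{-\vartheta+\e-o(1)}$. On a subsequence, $D=X^{\delta+o(1)}$ for a fixed $\delta\in[\e/4,1/2]$. For every fixed $K\ge2$, Lemma \ref{lem:amplify} now gives
$$
N_K(X,D)\ge X^{2-\vartheta+\e-o(1)}=X^{1+\theta_0+\e-o(1)}.
$$
This contradicts Lemma \ref{lem:uniform}, applied with $\theta_0<\theta<\min\{\theta_0+\e,1/6\}$.
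\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BV}]
We may assume that $\e<\vartheta$. Apply Theorem \ref{thm:pairs} with $\e/2$ in place of $\e$, and call the resulting constant $\eta'$. For the moduli that occur in an exceptional pair, use the trivial bound $\Delta(X;q,a)\ll X/q$. For $1/2\le Q\le X^{\vartheta-\e}$ we get
$$
\sum_{q\sim Q}\max_{(a,q)=1}|\Delta(X;q,a)|\ll X^{1-\eta'}+Q^2X^{-\vartheta+\e/2}\cdot\frac XQ\ll X^{1-\eta'}+X^{1-\e/2}.
$$
Summing over dyadic $Q$ proves the theorem with any positive $\eta<\min\{\eta',\e/2\}$.
\end{proof}

\begin{rem}\label{rem:limit}
A random model suggests that $N_K(X,D)$ has size about $X^2/D^K$ as long as this is large. Suppose one knew only that for each $\delta>0$ there is a $K$ with $N_K(X,X^{\delta+o(1)})\le X^{1+o(1)}$. The proofs above would then give Theorem \ref{thm:BV} with $1$ in place of $\vartheta$. Our bounds are furthest from this for four-term progressions with $\delta$ close to $0.3$.
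\end{rem}

\subsection{The least squarefree integer}
If $a\bmod q$ contains no squarefree integer up to $X$, then for a prime $r\nmid q$ the class $a\bar r\bmod q$ contains almost none up to $X/r$, where $r\bar r\equiv1\pmod q$. This produces many bad classes at smaller heights, and allows us to choose the height to suit $D$.

\begin{proof}[Proof of Theorem \ref{thm:least}]
Let $\theta_1:=(13-3\sqrt{15})/17=0.0812\ldots$ be the smaller root of $17\theta^2-26\theta+2$, so that $\lambda=1/(1-\theta_1)$. Fix
$$
\theta_1<\theta<\theta_2<1/11\quad\text{with}\quad1/(1-\theta_2)\le\lambda+\e,
$$
and put $X:=Q^{1/(1-\theta_2)}$. Call $q\sim Q$ \emph{bad} if some reduced class $a_q\bmod q$ contains no squarefree integer up to $X$. By dyadic summation, it suffices to find $\eta>0$ such that there are at most $Q^{1-\eta}$ bad moduli for all large $Q$. Suppose instead that there are $Q^{1-o(1)}$ of them along a sequence $Q\to\infty$.

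\smallskip
\noindent\emph{Step 1: choosing $D$.} Fix an integer $T\ge2$ with $\theta_2/T\le2(\theta_2-\theta)$, and put $Z:=X^{\theta_2/T}$, so that $X=QZ^T$. For each bad $q$ there are $Z^{T-1}X^{-o(1)}$ tuples of primes $r_i\sim2^{-i}Z$, $1\le i<T$, none of which divides $q$. For each tuple, consider the positive integers $m\le QZ$ with
$$
mr_1\cdots r_{T-1}\equiv a_q\pmod q.
$$
They form a reduced progression modulo $q$, with $V\asymp Z$ terms. None of the products $mr_1\cdots r_{T-1}\le X$ is squarefree. The $r_i$ are distinct, and only $O(1)$ of the terms $m$ are divisible by one of them. So all but $O(1)$ of the terms are divisible by the square of a prime. The primes $p\le Z^{1/2}$ account for at most $V\sum_pp^{-2}+Z^{1/2}\le V/2+Z^{1/2}$ terms, which leaves $\gg Z$ terms for the larger primes.

By the pigeonhole principle, there are $D\in[Z^{1/2},X^{1/2}]$ and a set $\mc U$ of $X^{1-o(1)}$ such tuples $(q,r_1,\dots,r_{T-1},m)$ with $m\in\mc B(QZ,D)$. On a subsequence, $D=X^{\delta+o(1)}$ for a fixed $\delta\in(0,1/2]$.

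\smallskip
\noindent\emph{Step 2: lower bounds at several heights.} For $0\le s<T$ put
$$
X_s:=X/Z^s=X^{x_s},\qquad x_s:=1-s\theta_2/T.
$$
Sort $\mc U$ by the prefix $(q,r_1,\dots,r_s)$. There are $O(QZ^s)$ prefixes, and each belongs to $O(Z^{T-s})$ tuples. Since $|\mc U|=QZ^TX^{-o(1)}$, at least $QZ^sX^{-o(1)}$ prefixes belong to at least $Z^{T-s}X^{-o(1)}$ tuples each.

For such a prefix, the integers $mr_{s+1}\cdots r_{T-1}$ lie in $\mc B(X_s,D)$ and in the class $a_q\overline{r_1\cdots r_s}\bmod q$. By the divisor bound, at least $Z^{T-s}X^{-o(1)}=X_s^{1-o(1)}/Q$ of them are distinct. Different prefixes with the same $q$ give different classes, since the products $r_1\cdots r_s$ are distinct integers not exceeding $X^{\theta_2}<q$. As $X_s/Q\ge Z$, Lemma \ref{lem:amplify} applies with $X_s$ in place of $X$. For every fixed $K\ge2$ it gives
\begin{equation}\label{eq:lower}
N_K(X_s,D)\ge X^{-o(1)}QZ^s(X_s/Q)^2=X^{x_s+\theta_2-o(1)}.
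\end{equation}

\smallskip
\noindent\emph{Step 3: the contradiction.} Let $k:=\lfloor(1+\theta)/\delta\rfloor\ge2$. Comparing \eqref{eq:lower} for $K=k$ with Proposition \ref{prop:key}(i), we find that $|k\delta-x_s|\ge\theta_2$ for every $s$. The intervals $(x_s-\theta_2,x_s+\theta_2)$ cover
$$
(1-2\theta_2+\theta_2/T,\ 1+\theta_2)\supseteq(1-2\theta,\ 1+\theta].
$$
Therefore $k\delta\le1-2\theta$, while $(k+1)\delta>1+\theta$.

We claim that \eqref{eq:cond} holds. If $k=2$, its right-hand side is
$$
\frac13(6\delta-2-2\theta)(3-6\delta-6\theta)\le\frac{(1-8\theta)^2}{12}<3\theta^2,
$$
because $1/14<\theta<1/11$. If $k\ge3$, then $\delta\le(1-2\theta)/3$, and the right-hand side is at most $2(\delta-3\theta)(1-2\delta-2\theta)$. This expression increases with $\delta$ for $\delta\le(1+4\theta)/4$, a range that includes $(1-2\theta)/3$ since $\theta>1/20$. It is therefore at most
$$
\frac29(1-11\theta)(1-2\theta)=3\theta^2+\frac{17\theta^2-26\theta+2}9<3\theta^2.
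$$
This proves the claim. Proposition \ref{prop:key}(ii) now gives $N_{k+1}(X,D)\le X^{1+\theta+o(1)}$, which contradicts \eqref{eq:lower} with $s=0$ and $K=k+1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:almost}]
Write the saving in Theorem \ref{thm:BV} as $X^{-2\eta}$. Each $q\le Q$ that violates the stated bound contributes more than $X^{1-\eta}/Q$ to the sum there, so there are $O_\e(QX^{-\eta})$ such $q$. The last assertion follows because $[1,Q]$ contains $\gg Q/\log X$ primes and $\gg_\kappa Q$ integers that are $X^\kappa$-smooth.
\end{proof}

\end{document}
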